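\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\tr}[1]{\xrightarrow{#1}}
\newcommand{\ball}[2]{\langle #1\rangle_{#2}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\op}[1]{\textup{\textsc{#1}}}

\title{Bisimilarity is P-complete for simple grammars\\
and EXPTIME-complete for context-free grammars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
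\maketitle

\begin{abstract}
We show that bisimilarity of simple grammars is decidable in polynomial time,
and is P-complete. The best previous algorithm, due to Poças, Silva and
Vasconcelos, takes exponential time. We also show that exponential time
suffices for arbitrary context-free grammars in Greibach normal form, that is,
for Basic Process Algebra. This improves the double-exponential bound of
Burkart, Caucal and Steffen and of Jančar, and matches Kiefer's lower bound.
Neither result assumes that the grammar is normed. As an application,
equivalence of context-free session types given by mutually recursive equations
is decidable in polynomial time.
\end{abstract}

\noindent\textbf{Keywords:} simple grammars, basic process algebra,
bisimulation, session types.

\section{Introduction}

Whether two finitely described systems behave alike is one of the oldest
algorithmic questions about automata. For context-free grammars the answer
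depends on which behaviour is observed. Equality of languages is
undecidable~\cite{BPS}. \emph{Bisimilarity}, which requires each system to match
the moves of the other step by step, is decidable for grammars in Greibach
normal form~\cite{CHS}. The processes of such grammars are known as Basic
Process Algebra (BPA). Their bisimilarity problem is EXPTIME-hard~\cite{Kiefer}
and belongs to 2-EXPTIME~\cite{BCS,Jancar}.

A grammar is \emph{simple} if its transitions are deterministic. This case
matters for programming languages, because a type checker for context-free
session types compares types by testing bisimilarity in a simple
grammar~\cite{TV,AMV}. Poças, Silva and Vasconcelos~\cite{PSV} solved it in time
polynomial in the size of the grammar and in the seminorms of the input words
and of the right-hand sides. Seminorms can be exponentially large, so their
bound is exponential in general. They left two questions open: whether simple
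grammars admit a polynomial-time algorithm, and whether the gap for general
grammars can be closed. We answer both.

\begin{thm}\label{thm:simple}
Bisimilarity of two words in a simple grammar is decidable in time polynomial in
the size of the grammar and the lengths of the words. The problem is P-complete.
\end{thm}

\begin{thm}\label{thm:general}
Bisimilarity of two words in a context-free grammar in Greibach normal form is
decidable in time $2^{n^{O(1)}}$, where $n$ is the input size. The problem is
EXPTIME-complete.
\end{thm}

The hardness in Theorem~\ref{thm:general} is Kiefer's. On the way to the upper
bound we show that two non-bisimilar words can be told apart in exponentially
many steps (Theorem~\ref{thm:depth}).

\subsection{Related work}

Table~\ref{tab:results} summarizes the bounds. A grammar is \emph{normed} if
every nonterminal can reach the empty word. For normed simple grammars,
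bisimilarity is language equivalence, which Korenjak and Hopcroft~\cite{KH}
proved decidable. Baeten, Bergstra and Klop~\cite{BBK} proved bisimilarity
decidable for all normed grammars. Hirshfeld, Jerrum and Moller~\cite{HJM}
obtained polynomial time, by combining Caucal's self-bisimulations~\cite{Caucal}
with compressed decompositions into primes.

Without normedness, decidability is due to Christensen, Hüttel and
Stirling~\cite{CHS}. Burkart, Caucal and Steffen~\cite{BCS} gave an elementary
procedure, and Jančar~\cite{Jancar} gave an explicit proof of the 2-EXPTIME
bound. We borrow his use of ultimately periodic words. His paper also proves an
exponential bound on the distinguishing depth for normed grammars.
Srba~\cite{Srba} proved PSPACE-hardness, which Kiefer~\cite{Kiefer} raised to
EXPTIME-hardness.

The work closest to Theorem~\ref{thm:simple} is that of Poças et
al.~\cite{PSV}. We use their uniqueness theorem for the equation
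$X\delta\sim Y\eta$, and their idea of recording the first solution that the
algorithm meets. We also use automata with compressed edge labels. Membership
for such automata was studied by Plandowski and Rytter~\cite{PR}. It is in P for
nonperiodic labels, by Lohrey and Mathissen~\cite{LM}, and for deterministic
automata, by Jeż~\cite{Jez}. Our automaton has to be constructed as well as run,
so we give a direct analysis.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
 & simple grammars & context-free grammars\\
\midrule
normed & in P \cite{HJM} & in P \cite{HJM}\\
unrestricted, previously & in EXPTIME \cite{PSV}
 & EXPTIME-hard \cite{Kiefer}, in 2-EXPTIME \cite{BCS,Jancar}\\
unrestricted, this paper & \textbf{P-complete} & \textbf{EXPTIME-complete}\\
\bottomrule
\end{tabular}
\caption{The complexity of bisimilarity.}\label{tab:results}
\end{table}

\subsection{Paper outline and technical contributions}

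Section~\ref{sec:background} collects standard facts. The proofs of the two
theorems are independent of each other.

Sections~\ref{sec:pairs}--\ref{sec:correct} treat simple grammars. In
Section~\ref{sec:pairs} we observe that a language equivalence test predicts
which kind of solution $X\delta\sim Y\eta$ can have. This removes the need for
backtracking. In Section~\ref{sec:folding} we present the \emph{folding
algorithm}, which certifies bisimilarity by a small automaton with compressed
labels. Section~\ref{sec:correct} analyses it. The main point is that an edge
can cause much work only if its label begins with a long periodic word, and in
that case the edge can be replaced by a loop of at most half its length, unless
a new decomposition is discovered.

Sections~\ref{sec:cancel}--\ref{sec:tables} treat general grammars. Here
$X\delta\sim X\eta$ no longer implies $\delta\sim\eta$, and the obvious bound on
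the number of exceptions is doubly exponential. In Section~\ref{sec:cancel} we
prove a singly exponential bound. The idea is to follow a norm-reducing path
only until the first answer that is not norm-reducing. Up to that moment all
words have polynomial length, and the resulting equations already behave like a
contraction. Section~\ref{sec:depth} deduces the bound on the distinguishing
depth, and Section~\ref{sec:tables} computes the approximants of bisimilarity up
to that depth.

Section~\ref{sec:types} gives the application to session types, and
Section~\ref{sec:conclusion} concludes.

\section{Background}\label{sec:background}

\subsection{Grammars and bisimilarity approximations}

A \emph{grammar} has finitely many nonterminals, terminals, and productions
$X\tr{a}\alpha$, where $X$ is a nonterminal, $a$ is a terminal and $\alpha$ is a
finite word of nonterminals. It is \emph{simple} if it has at most one production
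for each $X$ and $a$. Each production gives transitions
$X\delta\tr{a}\alpha\delta$, and we call $\alpha\delta$ an \emph{$a$-successor} of
$X\delta$. As in~\cite{Jancar}, words of nonterminals may be finite or ultimately
periodic. The letters $\alpha,\beta,\gamma,\mu,\nu,\rho$ always denote finite
words, and $\eps$ is the empty word.

For integers $k\le0$, let $\sim_k$ relate all words. For $k\geq1$, let
$\sigma\sim_k\tau$ if, for every $a$, each $a$-successor of either word is
related by $\sim_{k-1}$ to some $a$-successor of the other. These relations form
a decreasing chain of equivalences. Their intersection is \emph{bisimilarity},
written $\sim$ or $\sim_\infty$. The \emph{level} of a pair is
$\lev(\sigma,\tau)=\sup\{k:\sigma\sim_k\tau\}$.

We assume that every nonterminal has a production, so that $\sigma\sim_1\eps$
only if $\sigma=\eps$. A standard polynomial reduction, which preserves
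simplicity, ensures this~\cite[Section~2]{PSV}. We also assume that the words to
be compared are nonterminals $X_0,Y_0$: to compare $\alpha$ with $\beta$, add
$X_0\tr{a}\alpha$ and $Y_0\tr{a}\beta$. The input size $n$ exceeds the number of
nonterminals, the number of productions, and the total length of the right-hand
sides.

\subsection{Norms and canonical descendants}

The \emph{norm} $\nm\sigma$ is the length of a shortest path from $\sigma$ to
$\eps$, or $\infty$ if there is none. A word is \emph{normed} if its norm is
finite. Norms are additive, and bisimilar words have equal norms. A transition
lowers the norm by at most one. It is \emph{norm-reducing} if it lowers a finite
norm. We use the following facts throughout, often without mention.

\begin{prop}[Congruence {\cite[Section~3.1]{Jancar}}]\label{prop:basic}
Let $k\in\mathbb Z\cup\{\infty\}$.
\begin{enumerate}
\item If $\alpha\sim_k\beta$, then $\alpha\delta\sim_k\beta\delta$.
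\item If $\delta\sim_k\eta$, then $\alpha\delta\sim_{k+\nm\alpha}\alpha\eta$. In
particular $\alpha\delta\sim\alpha$ for unnormed $\alpha$.
\item If $\delta\sim_k\gamma\delta$ and $\gamma\ne\eps$, then
$\delta\sim_k\gamma^\omega$.
\end{enumerate}
\end{prop}

Norms are computable in polynomial time~\cite{HJM,Jancar}. The right-hand side
of a norm-reducing production contains only nonterminals of smaller norm. By
induction on the norm, a normed nonterminal $X$ therefore has
$\nm X\le2^n$. The same induction shows that \emph{every word reached from $X$ by
norm-reducing transitions has length at most $n$}. Indeed, after the first step
such a word is a concatenation of suffixes of right-hand sides that belong to
nonterminals of pairwise distinct norms.

For each normed $X$ fix a norm-reducing production $X\tr{a_X}\alpha_X$, and put
$[X\delta]_1=\alpha_X\delta$. Let $[\sigma]_i$ be the result of applying this step
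$i\ge0$ times, when defined. These words are the \emph{canonical descendants} of
$\sigma$. Note that $[X\delta]_{\nm X}=\delta$. A finite word $\alpha$ has at most
$|\alpha|2^n+1$ canonical descendants, each of length at most $|\alpha|+n$. For
$\nm Y\le\nm X<\infty$ we write
\[
 X/Y=[X]_{\nm Y}.
\]
This word is computable in polynomial time~\cite{HJM}.

\subsection{Compressed words}

A \emph{straight-line program} (SLP) is an acyclic list of definitions $Z=P$ or
$Z=Z_1Z_2$, where $P$ is a symbol. Each variable $Z$ generates one word
$\val(Z)$ and has a binary derivation tree. We number positions from $0$, and
write $w[{:}p]$ for the prefix of length $p$ and $w[p{:}]$ for the rest of $w$.

For words given by SLPs, the following can be computed in polynomial time: the
length, the symbol at a given position, an SLP for a given factor, whether two
words are equal, and the shortest $z$ such that a given nonempty word is a prefix
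of $z^\omega$~\cite{Plandowski,HJM,Lifshits}. Binary search then gives the
longest common prefix of two words.

\section{Flexible and rigid pairs}\label{sec:pairs}

In Sections~\ref{sec:pairs}--\ref{sec:correct} the grammar is simple. Following
a path from $\alpha$ to $\eps$ on both sides gives \emph{left cancellation}: if
$\alpha$ is normed and $\alpha\delta\sim\alpha\eta$, then $\delta\sim\eta$.

Let $\Lang(\alpha)$ be the set of terminal words $u$ with $\alpha\tr{u}\eps$.
This language is prefix-free. Fix a linear order on the nonterminals such that
$\nm Q<\nm P$ implies $Q<P$.

\begin{defi}[Flexible pair, rigid pair]
A pair $\{P,Q\}$ of nonterminals with $Q<P$ is \emph{flexible} if both are normed
and $\Lang(P)=\Lang(Q(P/Q))$. Otherwise it is \emph{rigid}.
\end{defi}

Flexibility is decidable in polynomial time. Deleting the unnormed nonterminals
and all productions that mention them preserves these languages and leaves a
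normed simple grammar, to which~\cite{HJM} applies. The uniqueness in the second
item below is due to Poças et al.~\cite[Section~3]{PSV}. What we add is that
languages determine which item applies.

\begin{lem}[Dichotomy]\label{lem:dichotomy}
Let $Q<P$ and $P\delta\sim Q\eta$.
\begin{enumerate}
\item If $\{P,Q\}$ is flexible, then $P\sim Q(P/Q)$.
\item If $\{P,Q\}$ is rigid and $P\delta'\sim Q\eta'$, then
$P\delta\sim P\delta'$.
\end{enumerate}
\end{lem}

\begin{proof}
If $P$ is unnormed, the pair is rigid and $P\delta\sim P\sim P\delta'$. Otherwise
both nonterminals are normed. Fix $u\in\Lang(Q)$ of length $\nm Q\le\nm P$. Then
$P\tr{u}\beta$ for a unique $\beta$, and $\beta\delta\sim\eta$. Hence
$P\delta\sim Q\beta\delta$.

Suppose that $\Lang(P)=\Lang(Q\beta)$. The pairs $(\mu,\nu)$ with
$\Lang(\mu)=\Lang(\nu)$ and $\mu\delta\sim\nu\delta$ form a bisimulation. Indeed,
in such a pair $\mu=\eps$ iff $\nu=\eps$, and if both are nonempty then they
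enable the same terminals and their successors inherit both conditions. Thus
$P\sim Q\beta$. The norm-reducing path from $P$ to $P/Q$ is matched by a
norm-reducing path of length $\nm Q$ from $Q\beta$, which ends in $\beta$. So
$\beta\sim P/Q$. Therefore $P\sim Q(P/Q)$, and the pair is flexible.

Suppose that $\Lang(P)\ne\Lang(Q\beta)$. Then the pair is rigid, since
flexibility and prefix-freeness would give $\Lang(\beta)=\Lang(P/Q)$. Fix a
shortest word $v$ in the symmetric difference, say
$v\in\Lang(\mu)\setminus\Lang(\nu)$ with $\{\mu,\nu\}=\{P,Q\beta\}$. No proper
prefix of $v$ lies in $\Lang(\mu)$, so none lies in $\Lang(\nu)$. As
$\mu\delta\sim\nu\delta$, we get $\nu\tr{v}\gamma$ with $\gamma\ne\eps$ and
$\delta\sim\gamma\delta$. The word $\gamma$ does not depend on $\delta$ or $\eta$.
Hence $\delta\sim\gamma^\omega\sim\delta'$.
\end{proof}

\section{The folding algorithm}\label{sec:folding}

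The algorithm assumes that $X_0\sim Y_0$ and derives consequences. It stops when
it finds a contradiction, or when the consequences justify one another. The
justification is a deterministic automaton in which words claimed to be bisimilar
are accepted from a common state. It is built by identifying points on paths, in
the spirit of Stallings' foldings~\cite{Stallings}.

\subsection{Data and basic operations}

Add a fresh nonterminal $\bot$ with the single production $\bot\tr{d}\bot$, where
$d$ is a fresh terminal. For words without $\bot$ we have
$\alpha\bot\sim_k\beta\bot$ iff $\alpha\sim_k\beta$. The algorithm maintains the
following data.
\begin{itemize}
\item \emph{Rules} $P\mapsto Q(P/Q)$, where $Q<P$ and $\{P,Q\}$ is flexible, with
at most one rule for each $P$. Initially there are none. A nonterminal without a
rule is a \emph{letter}. A rule replaces $P$ by smaller nonterminals, so
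exhaustive rewriting turns any $\alpha$ into a word of letters $\varphi(\alpha)$.
\item A family of \emph{texts}, partitioned into \emph{classes}. A text is a word
of normed letters followed by one unnormed letter, and is stored as an SLP. The
same word may occur several times in the family.
\item For some rigid pairs of letters $\{P,Q\}$, an \emph{entry}. It consists of
two texts in one class, beginning with $P$ and with $Q$ respectively.
\end{itemize}
There are four basic operations, in which $\sigma,\tau$ are finite unnormed words.
\begin{itemize}
\item $\op{Post}(\sigma,\tau)$ deletes everything after the first unnormed
nonterminal of each word, applies $\varphi$, and makes the two results a new
class.
\item $\op{Unfold}(\sigma,\tau)$ stops with `NO' if $\sigma$ and $\tau$ enable
different terminals. Otherwise it posts the pair of $a$-successors for every
enabled $a$.
\item $\op{Refine}(P,Q)$, for a flexible pair of letters, adds the rule of that
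pair and starts a new round.
\item $\op{Register}(\sigma,\tau)$ applies to suffixes of texts with first letters
$P\ne Q$, where $\{P,Q\}$ has no entry. If the pair is flexible, it calls
$\op{Refine}(P,Q)$. Otherwise it posts $(\sigma,\tau)$, makes the two new texts
the entry of $\{P,Q\}$, and unfolds $(\sigma,\tau)$.
\end{itemize}

\subsection{Rounds and phases}

A \emph{round} begins by discarding everything except the rules. It posts
$(X_0\bot,Y_0\bot)$ and unfolds $(P\bot,Q(P/Q)\bot)$ for every rule. It then
executes \emph{phases}, each of which proceeds as follows.

\begin{description}
\item[Step 1.] Look for a class $q$ that contains texts $\sigma,\tau$ with first
letters $P\ne Q$, but does not contain an entry of $\{P,Q\}$. If there is none,
go to Step~2. Otherwise, call $\op{Register}(\sigma,\tau)$ if the pair has no
entry, and merge $q$ with the class of the entry if it has one. Start a new
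phase.

\item[Step 2.] Build an automaton whose states are the classes and one accepting
state. For each class $q$ and each letter that begins a text of $q$, choose one
such text $T_e$, and create an edge $e$ from $q$ to the accepting state with label
$h_e=T_e$.

\item[Step 3.] Run each text from its class, using the procedure \op{Read} below.
If all texts are accepted, stop with `YES'.

\item[Step 4.] Take a failed run. Let $q$ be the last class it visited, and let
$\sigma$ be the suffix that was then unread. Let $e$ be the edge from $q$ for the
first letter of $\sigma$, or any edge from $q$ if there is no such edge. Let $p$
be the length of the longest common prefix of $T_e$ and $\sigma$. Let $P\neq Q$
be the first letters of $T_e[p{:}]$ and $\sigma[p{:}]$.
\begin{enumerate}
\item[(a)] If $\{P,Q\}$ has no entry, call
$\op{Register}(T_e[p{:}],\sigma[p{:}])$ and start a new phase.
\item[(b)] If its entry lies in the class $q'$ and $p=0$, merge $q$ with $q'$ and
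start a new phase.
\item[(c)] If its entry lies in the class $q'$ and $p>0$, \emph{cut} $e$: give it
the label $T_e[{:}p]$ and the target $q'$. Return to Step~3.
\end{enumerate}
\end{description}

The label $h_e$ will always be a nonempty prefix of $T_e$, so the automaton is
deterministic. It will be a proper prefix, and hence normed, exactly when the
target of $e$ is a class. A text has its only unnormed letter at the end.
Consequently a run can fail only at a letter that it cannot read. In Step~4 the
letters $P,Q$ therefore exist, and $p<|h_e|$. In case~(b) no text of $q$ begins
with $Q$, so $q'\ne q$.

\subsection{Compressed runs and the periodic shortcut}

Take one SLP for all texts of the phase. Think of each edge as subdivided into
single letters. A \emph{configuration} is a state, or a pair $(e,p)$ with
$0<p<|h_e|$.

The call $\op{Read}(Z,c)$ computes the configuration reached from $c$ by reading
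$\val(Z)$. If $c$ is a class, it selects the edge $e$ for the first letter of
$\val(Z)$ and sets $p=0$; the run fails if there is no such edge. Otherwise
$c=(e,p)$. There are then three cases.
\begin{itemize}
\item If $\val(Z)$ is a prefix of $h_e[p{:}]$, the call returns the resulting
configuration.
\item If $h_e[p{:}]$ is a proper prefix of $\val(Z)$, the call \emph{splits}: with
$Z=Z_1Z_2$, it returns $\op{Read}(Z_2,\op{Read}(Z_1,c))$.
\item Otherwise the run fails.
\end{itemize}
Results are memoized during one execution of Step~3, which ends at the first
failure. We keep track of positions. Thus each call that is not answered from
memory belongs to a definite node in the derivation tree of a text, and $c$ is
the configuration of the actual run at that node.

It remains to describe one shortcut. For an edge $e$, let $L$ be the power of two
with $L\le|h_e|<2L$. An \emph{epoch} of $e$ is a maximal part of a phase in which
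$L$ is constant. Put $w=T_e[{:}L]$, and let $z$ be the shortest word such that $w$
is a prefix of $z^\omega$. The epoch is \emph{periodic} if $2|z|\le L$. In that
case $z$ occurs twice in a text, so it is normed.

During an epoch we collect \emph{marks} for $e$. These are suffixes of texts,
remembered together with their positions, and they arise in two ways.
\begin{itemize}
\item When a call splits on $e$, we mark the suffix that starts $p$ letters before
its node. This is where the run entered $e$.
\item Just before a cut of $e$ with $p\ge L$, we mark the suffix $\sigma$ of
Step~4.
\end{itemize}
Every mark begins with $w$. In a periodic epoch, let $\lambda(\sigma)$ be the
length of the longest common prefix of the mark $\sigma$ and $z^\omega$. It can be
computed by comparing $\sigma$ with $\sigma[|z|{:}]$. As $z$ is normed,
$\lambda(\sigma)<|\sigma|$. The letter of $\sigma$ at position $\lambda(\sigma)$ is
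its \emph{exit letter}. A \emph{triple} consists of three marks with the same exit
letter, whose values $\lambda_1<\lambda_2<\lambda_3$ are congruent modulo $|z|$.

\begin{description}
\item[Shortcut.] As soon as the marks of a periodic epoch contain a triple,
abandon the current step. Let $Q$ be the exit letter, and let $P\ne Q$ be the
letter of $z^\omega$ at position $\lambda_1$. If $\{P,Q\}$ is flexible, call
$\op{Refine}(P,Q)$. Otherwise turn $e$ into a loop at its source with label $z$,
and restart Step~3. This ends the epoch, since $|z|<L$.
\end{description}

\section{Correctness of the algorithm}\label{sec:correct}

\subsection{`YES'-soundness}

\begin{lem}\label{lem:yes}
If the algorithm stops with `YES', then $X_0\sim Y_0$.
\end{lem}

\begin{proof}
Consider the last round and its last automaton. We prove by induction on $k$ that
\begin{enumerate}
\item[(i)] $P\sim_kQ(P/Q)$ for every rule, and
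\item[(ii)] any two words accepted from the same configuration are related by
$\sim_k$.
\end{enumerate}
Both are trivial for $k=0$. Assume them for $k$. By (i),
$\alpha\sim_k\varphi(\alpha)$ for all $\alpha$. So by (ii) every posted pair is in
$\sim_k$, and hence every unfolded pair is in $\sim_{k+1}$. This gives (i) for
$k+1$.

For (ii), only $\eps$ is accepted from the accepting state. Let $P\sigma$ and
$Q\tau$ be accepted from another configuration. If $P=Q$, then $\sigma\sim_k\tau$,
so $P\sigma\sim_{k+1}P\tau$. If $P\ne Q$, the configuration is a class with texts
beginning with $P$ and with $Q$. By Step~1 it contains the entry
$(P\sigma_0,Q\tau_0)$. Both texts of the entry are accepted from it, so
$\sigma\sim_k\sigma_0$ and $\tau\sim_k\tau_0$. The entry was unfolded, and therefore
$P\sigma\sim_{k+1}P\sigma_0\sim_{k+1}Q\tau_0\sim_{k+1}Q\tau$.

Thus all posted pairs are bisimilar, including $(X_0\bot,Y_0\bot)$.
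\end{proof}

\subsection{`NO'-soundness}

\begin{lem}\label{lem:no}
If $X_0\sim Y_0$, then the algorithm does not stop with `NO'.
\end{lem}

\begin{proof}
We show that three invariants hold. The two sides of each rule are bisimilar. The
texts of each class $q$ are bisimilar, so that we may write $q$ for any of them.
Finally, $q\sim h_eq'$ for each edge $e$ from $q$ to a class $q'$. By left
cancellation, the invariants imply that $\sigma\sim q$ whenever a run is at the
class $q$ with $\sigma$ unread. In particular, every mark of an edge is bisimilar
to the source of that edge.

Posting or unfolding a bisimilar pair preserves the invariants and does not
produce `NO'. The same holds for registering such a pair, by
Lemma~\ref{lem:dichotomy}(1). The pairs used at the start of a round and in
Step~1 are bisimilar. In Step~4 we have $T_e\sim q\sim\sigma$, so
$T_e[p{:}]\sim\sigma[p{:}]$ by left cancellation. If the pair of first letters has
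an entry, it is rigid, and by Lemma~\ref{lem:dichotomy}(2) the words at hand are
bisimilar to the texts of the entry. This justifies all merges and cuts.

Consider a shortcut at an edge with source $q$, caused by the marks
$\sigma_1,\sigma_2,\sigma_3$. All three are bisimilar to $q$. Left cancellation
gives
\[
 \sigma_3[\lambda_1{:}]\sim\sigma_1[\lambda_1{:}]
 \qquad\text{and}\qquad
 \sigma_3[\lambda_2{:}]\sim\sigma_2[\lambda_2{:}].
\]
In both pairs the first letters are $P$ and $Q$. If $\{P,Q\}$ is flexible,
Lemma~\ref{lem:dichotomy}(1) justifies the new rule. Otherwise
Lemma~\ref{lem:dichotomy}(2) gives
$\sigma_3[\lambda_1{:}]\sim\sigma_3[\lambda_2{:}]$. Put
$r=(\lambda_2-\lambda_1)/|z|\geq1$. Then
\[
 \sigma_3=z^r\,\sigma_3[{:}\lambda_1]\,\sigma_3[\lambda_2{:}]
 \sim z^r\,\sigma_3[{:}\lambda_1]\,\sigma_3[\lambda_1{:}]=z^r\sigma_3 .
\]
So $q\sim z^\omega\sim zq$, which justifies the loop.
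\end{proof}

\subsection{Termination}

The bounds in this subsection do not assume that $X_0\sim Y_0$.

\begin{lem}[Size of the data]\label{lem:size}
There are $O(n)$ rounds. Each has $O(n^3)$ texts and $O(n^3)$ phases, and its texts
have a common SLP of polynomial size.
\end{lem}

\begin{proof}
Each round but the last adds a rule. A round creates $O(n^2)$ entries, so it
unfolds $O(n^2)$ pairs and posts $O(n^3)$ pairs. Each phase but the last creates
an entry or merges two classes.

Represent each text as $\varphi(\alpha)$ with $\alpha$ written explicitly. To take
a suffix, repeatedly rewrite the nonterminal that covers its first position, and
discard what lies to the left. This takes at most $n$ rewritings and lengthens
$\alpha$ by $O(n^2)$. Taking a successor adds at most $n$ more symbols. So each
registration increases the maximum length by $O(n^2)$, and all the words $\alpha$
have length $O(n^4)$. Together with the rules they give the SLP.
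\end{proof}

Let $g$ be the number of variables of the SLP in a given phase, and fix an epoch
of an edge. The \emph{window} of a mark $\sigma$ is its prefix of length $2L$, or of
length $\max(2L,\lambda(\sigma)+1)$ if the epoch is periodic. If $\sigma$ is shorter
than this, the window is all of $\sigma$. The \emph{signature} of the mark is the
pair $(Z,o)$, where $Z$ labels the lowest node of the derivation tree that covers
the window, and $o$ is the position of the window in $\val(Z)$. Counting
occurrences at their lowest covering node is a standard device in compressed
pattern matching; see~\cite{Lifshits}.

\begin{lem}[Few signatures]\label{lem:signatures}
As long as they contain no triple, the marks of an epoch have at most $10g$
signatures.
\end{lem}

\begin{proof}
We fix $Z$ and count the positions $o$. There is at most one if $|\val(Z)|=1$.
Otherwise let $Z=Z_1Z_2$ and $t=|\val(Z_1)|$. Each window contains the positions
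$t-1$ and $t$, and begins with $w$.

If the epoch is not periodic, then $t-2L<o<t$. Two occurrences of $w$ are more
than $L/2$ apart, so there are at most four positions.

Let the epoch be periodic. Put $b(o)=o+\lambda(\sigma)\geq o+L$, where $\sigma$ is
a mark with signature $(Z,o)$. This position lies in the window, so it depends
only on $Z$ and $o$. By minimality $z$ is not a proper power, so it occurs in
$z^\omega$ only at multiples of $|z|$. Hence, for two of our positions $o<o'$,
\begin{equation}\label{eq:sync}
 o'+|z|\le b(o)\quad\Longrightarrow\quad
 o'\equiv o \pmod{|z|}\ \text{ and }\ b(o')=b(o).
\end{equation}
Positions with different values of $b$ are therefore more than $L-|z|\geq L/2$
apart. So the positions with $t-2L<o<t$ give at most four values of $b$. The
positions with $o\le t-2L$ have $b(o)\ge t$, so by~\eqref{eq:sync} they give at most
one further value.

Positions with equal $b$ satisfy the premise of~\eqref{eq:sync}. Their marks thus
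have the same exit letter and distinct but congruent values of $\lambda$. As there
is no triple, each value of $b$ comes from at most two positions.
\end{proof}

\begin{lem}[Termination]\label{lem:time}
The folding algorithm runs in polynomial time.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:size} it suffices to consider one phase. Texts have length at
most $2^g$ and labels only shrink, so each edge has at most $g+1$ epochs.

A cut of $e$ that does not end the epoch has $L\le p<2L$, and it produces a mark.
The first mismatch between this mark and $T_e$ lies in the window, so the
signature determines $p$. Successive cuts have decreasing $p$. By
Lemma~\ref{lem:signatures}, an epoch has at most $10g$ such cuts. Every other cut,
and every shortcut, ends an epoch. Hence Step~3 is executed polynomially many
times.

In one execution of Step~3, each call $\op{Read}(Z,c)$ splits at most once. There
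are at most $g$ splitting calls for each class $c$. Consider a splitting call with
$c=(e,p)$, $p>0$, that does not trigger the shortcut. Let $(Z',o)$ be the signature
of its mark. The node of the call covers the last letter of the current occurrence
of $h_e$, but not the first. The node of the signature covers both, since
$|h_e|<2L$. So the node of the call lies on the path from $Z'$ to the position
$o+|h_e|-1$ of $\val(Z')$. This path has at most $g$ nodes, and each of them
determines $Z$ and $p$. Thus there are at most $10g^2$ such calls for each edge.

Only splitting calls make further calls, and each makes at most two. The numbers of
calls and marks are therefore polynomial. All remaining work consists of
polynomially many flexibility tests and operations on compressed words.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Lemmas~\ref{lem:yes}, \ref{lem:no} and~\ref{lem:time} give membership in P. For
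hardness we reduce from emptiness of context-free languages, which is
P-complete~\cite{JL}. Given an ordinary context-free grammar with start symbol $S$,
erase the terminals from its productions and label each production with its own
fresh terminal. Add $X\tr{b}X$ for every $X$, with $b$ fresh. The result is a simple
grammar, computable in logarithmic space, in which $S$ is unnormed iff the original
language is empty. Finally, $S$ is unnormed iff $S\sim SS$.
\end{proof}

\section{Cancellation in context-free grammars}\label{sec:cancel}

From now on the grammar need not be simple. We call a quantity \emph{exponential} if
it is at most $2^{p(n)}$ for a polynomial $p$ that does not depend on the grammar. A
word is \emph{short} if its length is at most $3n$. There are exponentially many
short words, and the normed ones have norm at most $M=3n2^n$.

\subsection{Alignment and contracting systems}

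\begin{defi}[Alignment]
Let $X,Y$ be normed and $m=\min(\nm X,\nm Y)$. An equivalence $X\delta\sim_kY\eta$ is
\emph{aligned} if $[X\delta]_m\sim_{k-m}[Y\eta]_m$.
\end{defi}

By Proposition~\ref{prop:basic}(2), for $\nm Y\le\nm X$ the equivalence
$X\delta\sim_kY\eta$ holds and is aligned iff
\begin{equation}\label{eq:aligned}
 (X/Y)\delta\sim_{k-\nm Y}\eta
 \qquad\text{and}\qquad
 X\delta\sim_kY(X/Y)\delta .
\end{equation}
The other equivalences are described by systems of the following kind.

\begin{defi}[System]
A \emph{system} is a tuple $(\alpha,\beta,\alpha',\beta',s)$ of four short words and
an integer $0\le s\le M$, where $\alpha,\alpha'$ are normed and
\[
 \nm\beta\ge\nm\alpha+s,\qquad \nm{\beta'}+s>\nm{\alpha'}.
\]
For $j\in\mathbb Z$, a \emph{$j$-solution} is a pair $(\delta,\eta)$ such that
\[
 \alpha\eta\sim_{j+s+\nm\alpha}\beta\delta,\qquad
 \alpha'\delta\sim_{j+\nm{\alpha'}}\beta'\eta .
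\]
\end{defi}

There are exponentially many systems. Every $j$-solution is also a
$(j-1)$-solution. The norm inequalities are chosen so that
\begin{equation}\label{eq:gain}
\begin{aligned}
 \delta_1\sim_i\delta_2&\ \Longrightarrow\
 \beta\delta_1\sim_{i+s+\nm\alpha}\beta\delta_2,\\
 \eta_1\sim_{i-1+s}\eta_2&\ \Longrightarrow\
 \beta'\eta_1\sim_{i+\nm{\alpha'}}\beta'\eta_2 .
\end{aligned}
\end{equation}
If we could cancel $\alpha$ and $\alpha'$, one pass through the two equations would
determine a solution to one more level of precision.

\begin{lem}[Sources of systems]\label{lem:sources}\leavevmode
\begin{enumerate}
\item If $\mu,\nu$ are short and $\nm\mu<\nm\nu$, then $\mu\delta\sim_k\nu\delta$ iff
$(\delta,\delta)$ is a $(k-\nm\mu)$-solution of $(\eps,\eps,\mu,\nu,0)$.
\item If $\nm Y\le\nm X<\infty$ and $X\delta\sim_kY\eta$ holds but is not aligned,
then $(\delta,\eta)$ is a $(k-\nm X)$-solution of a system
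$(Y,X,[X]_i,\beta',\nm X-\nm Y)$ with $1\le i\le\nm Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) restates the definition. For (2), let $m=\nm Y$. Non-alignment implies
$k>m$. Match the first $m$ canonical steps of $X\delta$ by a path
$Y\eta\to\beta_1\eta\to\dots\to\beta_m\eta$ with $[X]_i\delta\sim_{k-i}\beta_i\eta$.
Here $Y\to\beta_1\to\dots\to\beta_m$ is itself a path, because $Y$ cannot vanish in
fewer than $m$ steps. If all its steps were norm-reducing, then $\beta_m=\eps$ and
the equivalence would be aligned. Let step $i$ be the first that is not. The word
before this step has length at most $n$, so $|\beta_i|\le2n$. Moreover
$\nm{\beta_i}>m-i$. Take $\beta'=\beta_i$.
\end{proof}

\subsection{Counting failures of cancellation}

The \emph{ball} $\ball\delta k$ is the $\sim_k$-class of $\delta$, together with its
\emph{level} $k\in\mathbb Z$. Two balls are nested or disjoint. For $j\le k$, the
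balls $\ball\delta j$ and $\ball\eta k$ are disjoint iff $\delta\not\sim_j\eta$. The
\emph{width} of a family of balls, of arbitrary levels, is the supremum of the sizes
of its pairwise disjoint subfamilies. The width of a union of families is at most the
sum of their widths.

\begin{defi}[Singular ball]
Let $\alpha$ be normed. The ball $\ball\delta k$ is \emph{$\alpha$-singular} if there
is an $\eta\not\sim_k\delta$ with $\alpha\eta\sim_{k+\nm\alpha}\alpha\delta$. Let
$\kappa(\alpha)$ be the width of the family of $\alpha$-singular balls.
\end{defi}

This does not depend on the representative $\delta$. Balls of level at most $0$ are
never singular, and $\kappa(\eps)=0$.

\begin{lem}[Subadditivity]\label{lem:subadd}
For normed $\alpha,\beta$ we have $\kappa(\alpha\beta)\le\kappa(\alpha)+\kappa(\beta)$.
\end{lem}

\begin{proof}
Take pairwise disjoint $\alpha\beta$-singular balls. At most $\kappa(\beta)$ of them
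are $\beta$-singular. For each other ball $\ball\delta k$, the image
$\ball{\beta\delta}{k+\nm\beta}$ is $\alpha$-singular. These images are pairwise
disjoint. Indeed, if $\ball\delta j$ and $\ball\eta k$ are two such balls with
$j\le k$, then $\delta\not\sim_j\eta$, and so
$\beta\delta\not\sim_{j+\nm\beta}\beta\eta$ because $\ball\delta j$ is not
$\beta$-singular.
\end{proof}

We call $\ball\delta j$ the \emph{first ball}, and $\ball\eta{j+s}$ the \emph{second
ball}, of a $j$-solution $(\delta,\eta)$. By~\eqref{eq:gain} and
Proposition~\ref{prop:basic}(2), being a $j$-solution depends only on these two
balls. It is essential that the next bound is linear in $\kappa$, since it will be
iterated $n$ times.

\begin{lem}[Few solutions]\label{lem:solutions}
For a fixed system, the first balls of its $j$-solutions, over all $j$, form a family
of width at most $\kappa(\alpha)+\kappa(\alpha')+1$. So do the second balls.
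\end{lem}

\begin{proof}
Attach to a $j$-solution $(\delta,\eta)$ the balls
\[
 b_{2i}=\ball\delta i,\qquad b_{2i+1}=\ball\eta{i+s}.
\]
The indices range over all integers up to a \emph{last index}. This is $2j$ when we
count first balls, and $2j+1$ when we count second balls. Call an even index singular
if its ball is $\alpha'$-singular, and an odd index singular if its ball is
$\alpha$-singular. We claim the following.
\begin{quote}
$(*)$ Suppose that two solutions agree at the index $t$, that $t+1$ is an index of
both, and that $t+1$ is not singular for the first. Then they agree at $t+1$.
\end{quote}
Let the solutions be $(\delta_1,\eta_1)$ and $(\delta_2,\eta_2)$. If $t=2i$, both are
$i$-solutions. By~\eqref{eq:gain},
$\alpha\eta_1\sim_{i+s+\nm\alpha}\alpha\eta_2$, so $\eta_1\sim_{i+s}\eta_2$. If
$t=2i-1$, both are again $i$-solutions. By~\eqref{eq:gain},
$\alpha'\delta_1\sim_{i+\nm{\alpha'}}\alpha'\delta_2$, so $\delta_1\sim_i\delta_2$.
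This proves $(*)$.

Now take solutions whose last balls are pairwise disjoint. No two of them agree at
the smaller of their last indices. Any two agree at all sufficiently negative
indices. So by $(*)$ at most one solution has no singular index.

Consider two solutions whose greatest singular indices $t_1\le t_2$ have the same
parity. If their balls at these indices intersected, the solutions would agree at
$t_1$. By $(*)$ they would agree at all later common indices, which is impossible.
These singular balls are therefore disjoint. Hence at most $\kappa(\alpha')$ solutions
have an even greatest singular index, and at most $\kappa(\alpha)$ have an odd one.
\end{proof}

\begin{prop}[Few failures of cancellation]\label{prop:kappa}
For short normed words $\alpha$, the number $\kappa(\alpha)$ is exponential.
\end{prop}

\begin{proof}
Let $Z$ be a normed nonterminal and let $\ball\delta j$ be $Z$-singular, with witness
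$\eta$. Then $Z\delta\sim_{j+\nm Z}Z\eta$ is not aligned. Apply
Lemma~\ref{lem:sources}(2) to it in both directions, and keep the second equation each
time. This gives $i,i'\ge1$ and short words $\beta,\beta'$ such that, for
$\alpha=[Z]_i$ and $\alpha'=[Z]_{i'}$,
\[
 \alpha\eta\sim_{j+\nm\alpha}\beta\delta,\quad \nm\beta>\nm\alpha,\qquad
 \alpha'\delta\sim_{j+\nm{\alpha'}}\beta'\eta,\quad\nm{\beta'}>\nm{\alpha'}.
\]
So $\ball\delta j$ is the first ball of a solution of $(\alpha,\beta,\alpha',\beta',0)$.
The words $\alpha,\alpha'$ have length at most $n$, and their nonterminals have smaller
norm than $Z$.

List the normed nonterminals by nondecreasing norm. Let $\kappa_r$ be the maximum of
$\kappa$ over the first $r$ of them, with $\kappa_0=0$, and let $S$ be the number of
systems. Lemmas~\ref{lem:subadd} and~\ref{lem:solutions} give
$\kappa_r\le S(2n\kappa_{r-1}+1)$. Hence $\kappa_r\le(3nS)^r$, which is exponential as
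$r\le n$. Lemma~\ref{lem:subadd} extends the bound to short words.
\end{proof}

\subsection{A small set of exceptional words}

\begin{thm}[Exceptional words]\label{thm:C}
There is a set $C$ of exponentially many words that contains $\eps$ and all unnormed
nonterminals, is closed under canonical descendants, and has the following properties.
Call $\delta$ \emph{$k$-close} if $\delta\sim_kc$ for some $c\in C$.
\begin{enumerate}
\item Both balls of every solution of every system meet $C$.
\item If $\mu,\nu$ are short, $\nm\mu<\nm\nu$ and $\mu\delta\sim_k\nu\delta$, then
$\delta$ is $(k-\nm\mu)$-close.
\item If $X,Y$ are normed and $X\delta\sim_kY\eta$ holds but is not aligned, then
$\delta$ is $(k-\nm X)$-close and $\eta$ is $(k-\nm Y)$-close.
\item If $\rho$ is normed and $\rho\delta$ is $k$-close, then $\delta$ is
$(k-\nm\rho)$-close.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mathcal F$ be the family of all balls of solutions of systems. By
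Lemma~\ref{lem:solutions} and Proposition~\ref{prop:kappa}, its width is exponential.
Let $\Lambda$ be the finite set of words $\gamma_1\gamma_2^\omega$ with
$\gamma_2\neq\eps$ and $|\gamma_1|,|\gamma_2|\le6n+2nM$.

We first show that each ball of $\mathcal F$ meets $\Lambda$. Let $(\delta,\eta)$ be a
$j$-solution. If $j+s<0$, both balls contain every word. Otherwise, match a shortest
path from $\alpha$ to $\eps$ in the first equation. Since $\nm\beta\ge\nm\alpha+s$, this
gives $\eta\sim_{j+s}\gamma_1\delta$ with $\nm{\gamma_1}\ge s$ and $|\gamma_1|\le3n+nM$.
The second equation now gives
\[
 \alpha'\delta\sim_{j+\nm{\alpha'}}\beta'\gamma_1\delta,
 \qquad\text{where }\nm{\beta'\gamma_1}>\nm{\alpha'}.
\]
If $j\ge0$, matching a shortest path from $\alpha'$ to $\eps$ gives
$\delta\sim_j\gamma_2\delta$ with $0<|\gamma_2|\le6n+2nM$. If $j<0$, this holds for any
such $\gamma_2$. Hence $\delta\sim_j\gamma_2^\omega$ and
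$\eta\sim_{j+s}\gamma_1\gamma_2^\omega$.

Consider the sets $b\cap\Lambda$ for $b\in\mathcal F$. Distinct minimal sets among them
come from balls that are not nested, and hence disjoint. So there are exponentially many
minimal sets. Choose one word from each, add $\eps$ and the unnormed nonterminals, and
close under canonical descendants. Call the result $C$. A word $\gamma_1\gamma_2^\omega$
has at most $|\gamma_1\gamma_2|2^n+1$ canonical descendants, so $|C|$ is exponential.
Property (1) holds by construction, and (2) and (3) follow by Lemma~\ref{lem:sources}.

For (4), put $j=k-\nm\rho$; we may assume $j\ge1$. Choose a word $\rho_0$ of least norm
such that $\rho_0\delta\sim_{j+\nm{\rho_0}}c$ for some $c\in C$. We must show that
$\rho_0=\eps$. Otherwise write $\rho_0=P\rho'$ and $c=Qc'$.
\begin{itemize}
\item If $Q$ is unnormed, then $c\sim Q\rho'\delta$. By (2), $\rho'\delta$ is
$(j+\nm{\rho'})$-close.
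\item If $Q$ is normed and the equivalence is not aligned, then (3) gives the same
conclusion.
\item If it is aligned, then $[\rho_0]_m\delta\sim_{j+\nm{\rho_0}-m}[c]_m\in C$, where
$m=\min(\nm P,\nm Q)\geq1$.
\end{itemize}
Each case contradicts the choice of $\rho_0$.
\end{proof}

We fix this set $C$. It is used only in the analysis and is never computed.

\section{An exponential bound on the distinguishing depth}\label{sec:depth}

We first show that the second condition in~\eqref{eq:aligned} holds either for a reason
independent of $\delta$ or because $\delta$ is exceptional, up to an exponential loss of
precision. Put $E=n^2(M+1)$.

\begin{lem}[Generic or exceptional]\label{lem:generic}
Let $\nm Y\le\nm X<\infty$ and $X\delta\sim_kY(X/Y)\delta$. Then $X\sim_{k-E}Y(X/Y)$, or
$\delta$ is $(k-E)$-close.
\end{lem}

\begin{proof}
Write $e(X,Y)=\lev(X,Y(X/Y))$. Let $r<n^2$ be the number of pairs $(P,Q)$ with
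$\nm Q\le\nm P<\infty$ and $e(P,Q)<e(X,Y)$. We prove the statement with $(r+1)(M+1)$ in
place of $E$, by induction on $r$. We may assume that $e=e(X,Y)<k-(r+1)(M+1)$.

One of $X$ and $Y(X/Y)$ has a transition that the other cannot match within $\sim_e$.
Append $\delta$ and match this transition using $X\delta\sim_kY(X/Y)\delta$. We obtain
short words $\mu,\nu$ with
\[
 \mu\delta\sim_{k-1}\nu\delta,\qquad\mu\not\sim_e\nu .
\]
They are not both unnormed, as $k-1\ge e$. If their norms differ, $\delta$ is
$(k-1-M)$-close by Theorem~\ref{thm:C}(2). So let $\nm\mu=\nm\nu\le M$.

Take the greatest $i\le\nm\mu$ such that $[\mu]_i\delta\sim_{k-1-i}[\nu]_i\delta$ and
$[\mu]_i\not\sim_e[\nu]_i$. Then $i<\nm\mu$. Write $[\mu]_i=P\rho$ and $[\nu]_i=Q\rho'$,
where by symmetry $\nm Q\le\nm P$. If $P\rho\delta\sim_{k-1-i}Q\rho'\delta$ is not aligned,
then $\delta$ is $(k-1-\nm\mu)$-close by Theorem~\ref{thm:C}(3) and~(4).

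If it is aligned, the maximality of $i$ gives $(P/Q)\rho\sim_e\rho'$. Therefore
$P\rho\not\sim_eQ(P/Q)\rho$, and so $e(P,Q)<e$. By~\eqref{eq:aligned} we also have
$P\rho\delta\sim_{k-1-i}Q(P/Q)\rho\delta$. Apply the induction hypothesis to this
equivalence. Its first alternative fails, because $e(P,Q)<e<k-1-i-r(M+1)$. Hence
$\rho\delta$ is $(k-1-i-r(M+1))$-close. Since $1+i+\nm\rho\le M$,
Theorem~\ref{thm:C}(4) finishes the proof.
\end{proof}

The next proof shows that the finite levels in a suitable set of pairs leave no large
gap. Bounds for normed grammars follow the same general pattern; see~\cite{Jancar}.

\begin{thm}[Distinguishing depth]\label{thm:depth}
There is a polynomial $p$ such that, in every grammar of size $n$, we have $X_0\sim Y_0$
iff $X_0\sim_KY_0$, where $K=2^{p(n)}$.
\end{thm}

\begin{proof}
Let $\Pi$ be the set of pairs $(\mu c,\nu c')$ with $|\mu|,|\nu|\le2n$ and $c,c'\in C$. It
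has exponential size and contains $(X_0,Y_0)$. Put $H=ME+1$. We show that if some pair of
$\Pi$ has finite level $\ell>H$, then some pair of $\Pi$ has level in $[\ell-H,\ell-1]$.
All finite levels in $\Pi$ are then at most $|\Pi|H$, which proves the theorem.

Suppose not. Then
\begin{equation}\label{eq:gap}
 \text{every pair of $\Pi$ that is in $\sim_{\ell-H}$ is in $\sim_\ell$.}
\end{equation}
For $0\le h\le M$ put $W_h=\{\rho c:\nm\rho\le h,\ c\in C\}$ and $k_h=\ell-H+hE$. Thus
$1\le k_0\le k_h\le k_M=\ell-1$. If $h,i\ge1$ and $\sigma\in W_h$, then $[\sigma]_i$ lies
in $W_{h-1}$ whenever it is defined. We claim that
\begin{equation}\label{eq:lift}
 \sigma,\tau\in W_h\ \text{ and }\ \sigma\sim_{k_h}\tau
 \quad\Longrightarrow\quad\sigma\sim_\ell\tau .
\end{equation}
For $h=0$ this follows from~\eqref{eq:gap}. Let $h\ge1$ and $k=k_h$. Since
$C\subseteq W_{h-1}$, the induction hypothesis shows that every $(k-E)$-close word of
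$W_{h-1}$ is $\ell$-close. If one of $\sigma,\tau$ is empty, so is the other. Otherwise
write $\sigma=X\delta$ and $\tau=Y\eta$, where by symmetry $\nm Y\le\nm X$.

\begin{itemize}
\item \textbf{Case} $X,Y$ unnormed. Then $\sigma\sim X$ and $\tau\sim Y$.
Apply~\eqref{eq:gap} to $(X,Y)$.

\item \textbf{Case} $X$ unnormed, $Y$ normed. Then $X\eta\sim_kY\eta$. By
Theorem~\ref{thm:C}(2), $\eta$ is $(k-E)$-close, so $\eta\sim_\ell c$ for some $c\in C$.
Now $\sigma\sim X$ and $\tau\sim_\ell Yc$. Apply~\eqref{eq:gap} to $(X,Yc)$.

\item \textbf{Case} $X,Y$ normed, not aligned. In the same way, Theorem~\ref{thm:C}(3)
gives $\delta\sim_\ell c$ and $\eta\sim_\ell c'$ with $c,c'\in C$. Apply~\eqref{eq:gap} to
$(Xc,Yc')$.

\item \textbf{Case} $X,Y$ normed, aligned. By~\eqref{eq:aligned} and the induction
hypothesis, $(X/Y)\delta\sim_\ell\eta$. It remains to prove
$X\delta\sim_\ell Y(X/Y)\delta$. This equivalence holds at level $k$, so
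Lemma~\ref{lem:generic} applies. If $X\sim_{k-E}Y(X/Y)$, apply~\eqref{eq:gap} to
$(X,Y(X/Y))$. Otherwise $\delta\sim_\ell c$ for some $c\in C$, and we
apply~\eqref{eq:gap} to $(Xc,Y(X/Y)c)$.
\end{itemize}
This proves~\eqref{eq:lift}.

Take a pair of $\Pi$ of level $\ell$. Each successor of either component is bisimilar to a
word $\mu c$ with $\mu$ short and $c\in C$. For a component $Xc'\in C$, this holds because
$c'\in C$ when $X$ is normed, while $c'$ can be replaced by $\eps$ when $X$ is unnormed.
If $\mu$ is unnormed, truncate it after its first unnormed nonterminal, which belongs to
$C$. So each successor is bisimilar to a word of $W_M$. The successors of the two
components match within $\sim_{\ell-1}$, and hence within $\sim_\ell$
by~\eqref{eq:lift}. The pair is therefore in $\sim_{\ell+1}$, a contradiction.
\end{proof}

\section{Computing the approximants}\label{sec:tables}

By Theorem~\ref{thm:depth} it suffices to decide $\sim_K$. We build a table for each
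$k=1,\dots,K$ in turn. A ball is stored as its level $j$ and a representative of length
at most $\max(j,0)$. This is possible because a longer word is related by $\sim_j$ to its
prefix of that length. Negative levels may be stored as $0$.

\subsection{Tables and queries}

A \emph{$k$-list} is a list of pairwise disjoint balls, each of which has level less than
$k$ and meets $C$. It represents the union of its balls, and it has at most $|C|$ members.
Write $\Sol_k(\mu,\nu)=\{\delta:\mu\delta\sim_k\nu\delta\}$.

\begin{defi}[Table]
A \emph{table of level $k$} contains the following, for all $X,Y$ with $\nm Y\le\nm X$.
\begin{enumerate}
\item[(T1)] If both are unnormed: whether $X\sim_kY$.
\item[(T2)] If only $Y$ is normed: the balls $\ball\eta{k-\nm Y}$ with $X\sim_kY\eta$.
\item[(T3)] If both are normed: the pairs $(\ball\delta{k-\nm X},\ball\eta{k-\nm Y})$ such
that $X\delta\sim_kY\eta$ holds but is not aligned.
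\item[(T4)] If both are normed: a $k$-list for $\Sol_k(X,Y(X/Y))$.
\end{enumerate}
\end{defi}

The conditions in (T2) and (T3) depend only on the balls, and these balls meet $C$ by
Theorem~\ref{thm:C}. So a table contains $O(n^2|C|^2)$ balls, all of level less than $k$.
That the lists in (T4) exist is part of Lemma~\ref{lem:next}.

\begin{lem}[Queries]\label{lem:query}
Given tables of levels $1,\dots,k-1$, one can decide $\sigma\sim_j\tau$, for finite words
and $j\le k$, in time polynomial in $2^n$, $k$, $|C|$ and $|\sigma\tau|$.
\end{lem}

\begin{proof}
A query at level $k$ reduces, by definition, to at most $n^2$ queries at level $k-1$. Let
$j<k$. The query is trivial if $j\le0$ or one of the words is empty. Otherwise let
$\sigma=X\delta$ and $\tau=Y\eta$ with $\nm Y\le\nm X$, and use the table of level $j$.

If $X$ is unnormed, consult (T1), or test whether $\eta$ lies in a ball of (T2). If $X$ is
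normed, then by~\eqref{eq:aligned} the answer is positive iff one of the following holds:
$(\delta,\eta)$ lies in a pair of balls of (T3); or $(X/Y)\delta\sim_{j-\nm Y}\eta$ and
$\delta$ lies in a ball of (T4).

Each of these tests is a query at a level less than $j$. Its arguments are canonical
descendants of the original two words or of stored representatives. Memoization gives the
stated bound.
\end{proof}

\subsection{Building the next table}

In this subsection $1\le k\le K$, and tables of levels $1,\dots,k-1$ are given. By
Lemma~\ref{lem:query} we can compare balls of level at most $k$ in exponential time. We
always shorten representatives and remove duplicate balls. For normed $\rho$ and a set of
words $B$, put $\rho^{-1}B=\{\delta:\rho\delta\in B\}$.

\begin{lem}[Preimages]\label{lem:pre}
Let $\rho$ be short and normed, and let $j\le k$. The set $\rho^{-1}\ball\sigma j$ is a
union of at most $\kappa(\rho)+1$ balls of level $j-\nm\rho$, which can be computed in
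exponential time.
\end{lem}

\begin{proof}
The set is a union of such balls by Proposition~\ref{prop:basic}(2). If there are at least
two, all of them are $\rho$-singular. This gives the count.

The computation is trivial if $j\le0$ or $\rho=\eps$. For $\rho=Z_1\cdots Z_r$, take
preimages under $Z_1,\dots,Z_r$ in turn. After $i$ steps there are at most
$\kappa(Z_1\cdots Z_i)+1$ balls. For a single nonterminal $Z$ and $j\ge1$, the equivalence
$Z\delta\sim_j\sigma$ implies $\alpha_Z\delta\sim_{j-1}\sigma'$ for some $a_Z$-successor
$\sigma'$ of $\sigma$. So compute $\alpha_Z^{-1}\ball{\sigma'}{j-1}$ recursively for each
such $\sigma'$. This yields balls of level $j-\nm Z$, and we keep those whose
representative $\delta$ satisfies $Z\delta\sim_j\sigma$.

By Proposition~\ref{prop:kappa}, a call for $Z$ makes exponentially many queries and
exponentially many calls for nonterminals of smaller norm. The recursion has depth at most
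$n$, so the total time is exponential.
\end{proof}

\begin{lem}[Solving a system]\label{lem:solve}
If $j+s+\nm\alpha\le k$ and $j+\nm{\alpha'}\le k$, then the pairs of balls of the
$j$-solutions of a system $(\alpha,\beta,\alpha',\beta',s)$ can be listed in exponential
time.
\end{lem}

\begin{proof}
For $j\le-s$ there is only one candidate pair, and we test it. Otherwise we list the pairs
for $i=-s,\dots,j$ in turn. By Theorem~\ref{thm:C}(1) each list has at most $|C|^2$
members. An $i$-solution $(\delta,\eta)$ is an $(i-1)$-solution, so
$\eta\sim_{i-1+s}\eta_0$ for a representative $\eta_0$ in the previous list.
By~\eqref{eq:gain},
\[
 \delta\in(\alpha')^{-1}\ball{\beta'\eta_0}{i+\nm{\alpha'}},\qquad
 \eta\in\alpha^{-1}\ball{\beta\delta}{i+s+\nm\alpha},
\]
and the second set depends only on $\ball\delta i$. Lemma~\ref{lem:pre} thus produces
exponentially many candidate pairs. We test both equations on each.
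\end{proof}

\begin{lem}[Next table]\label{lem:next}
A table of level $k$ exists and can be computed in exponential time.
\end{lem}

\begin{proof}
We obtain (T1) from Lemma~\ref{lem:query} and (T2) from Lemma~\ref{lem:pre}. For (T3), use
Lemma~\ref{lem:solve} to list the $(k-\nm X)$-solutions of all systems of the form given in
Lemma~\ref{lem:sources}(2). Each satisfies $X\delta\sim_kY\eta$, and we keep those that are
not aligned.

For (T4), note that sets given by $k$-lists are closed under three operations, each
computable in exponential time. For a union, keep the maximal balls. For an intersection,
keep the smaller ball from each intersecting pair. For a preimage under a short normed
word, use Lemma~\ref{lem:pre}; the resulting balls meet $C$ by Theorem~\ref{thm:C}(4). The
empty set and the set of all words also have $k$-lists. Every result has at most $|C|$
balls, however many operations are performed.

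By the definition of $\sim_k$, the set $\Sol_k(X,Y(X/Y))$ is obtained by polynomially many
unions and intersections from sets $\Sol_{k-1}(\mu_0,\nu_0)$ with $|\mu_0|,|\nu_0|\le2n$.
We compute $k$-lists for these by a recursion on sets $\Sol_j(\mu,\nu)$, where $j<k$ and
$\mu,\nu$ are canonical descendants of $\mu_0,\nu_0$, and hence short.
\begin{itemize}
\item If $j\le0$, or $\mu=\nu=\eps$, or both words are unnormed, then the set contains all
words if $\mu\sim_j\nu$, and is empty otherwise.
\item If the norms differ, say $\nm\mu<\nm\nu$, the set is the union of the first balls of
the $(j-\nm\mu)$-solutions of $(\eps,\eps,\mu,\nu,0)$. These balls meet $C$, and
Lemma~\ref{lem:solve} lists them.
\item Otherwise $\mu=P\rho$ and $\nu=Q\rho'$ have the same finite norm, and by symmetry
$\nm Q\le\nm P$. Let $D=\Sol_j(P,Q(P/Q))$, which is given by (T4) at level $j$. Let
$(b,b')$ range over (T3) for $P,Q$ at level $j$. By~\eqref{eq:aligned},
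\[
 \Sol_j(\mu,\nu)=\bigcup_{(b,b')}\bigl(\rho^{-1}b\cap(\rho')^{-1}b'\bigr)
 \ \cup\ \Bigl(\rho^{-1}D\cap\Sol_{j-\nm Q}\bigl((P/Q)\rho,\rho'\bigr)\Bigr).
\]
\end{itemize}
The last case makes a single recursive call, on words of smaller norm. So the recursion has
at most $M+1$ steps, each with exponentially many list operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $K$ be as in Theorem~\ref{thm:depth}. Compute tables of levels $1,\dots,K-1$ by
Lemma~\ref{lem:next}, and decide $X_0\sim_KY_0$ by Lemma~\ref{lem:query}. The bounds on the
size of a table and on the time needed to build it are uniform in $k\le K$. The total time
is therefore exponential. EXPTIME-hardness is due to Kiefer~\cite{Kiefer}.
\end{proof}

\section{Context-free session types}\label{sec:types}

Context-free session types are built from messages $?M$ and $!M$, choices
$\oplus\{\ell:T_\ell\}$ and $\&\{\ell:T_\ell\}$, the empty protocol $\mathsf{skip}$,
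sequential composition, and recursion. Two types are equivalent if they are bisimilar, where
the actions are messages and choice labels. Poças et al.~\cite{PSV} obtain polynomial time
when recursion is written with a $\mu$-binder, because seminorms are then linear. They point
out that a polynomial algorithm for simple grammars would also cover types given by mutually
recursive equations $x_i=T_i$. There, equations such as $x_{i+1}=x_i;x_i$ produce exponential
norms.

We check that the usual translation has polynomial size. Give a nonterminal to each message
and each choice. Each type then flattens to a word of such nonterminals and names $x_i$, with
$\mathsf{skip}$ becoming $\eps$. A message has one production, leading to $\eps$. A choice has
one production for each label, leading to the word of that branch. Repeatedly erase everywhere
any name whose word is empty. The equations are \emph{contractive} if, among the remaining
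names, the relation ``the word of $x$ begins with $y$'' is acyclic. In that case process the
names in topological order. A name $x$ with word $Y\beta$ receives a production
$x\tr{a}\gamma\beta$ for each production $Y\tr{a}\gamma$.

The resulting grammar is simple. Each right-hand side consists of one original right-hand side
and at most one suffix from each equation, so the size is polynomial. Theorem~\ref{thm:simple}
gives the following.

\begin{cor}
Equivalence of context-free session types given by contractive systems of equations is
decidable in polynomial time.
\end{cor}

\section{Conclusion}\label{sec:conclusion}

Bisimilarity is P-complete for simple grammars and EXPTIME-complete for context-free grammars.
We have not optimized the polynomials in either upper bound, and we have not implemented the
folding algorithm. It would be useful to know whether its running time can be brought close to
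that of the algorithms for normed grammars, and how it compares in practice with the
basis-updating algorithm of~\cite{PSV}.

\begin{thebibliography}{99}\small

\bibitem{AMV} B.~Almeida, A.~Mordido, V.~T. Vasconcelos.
Deciding the bisimilarity of context-free session types. In \emph{TACAS}, 2020.

\bibitem{BBK} J.~C.~M. Baeten, J.~A. Bergstra, J.~W. Klop.
Decidability of bisimulation equivalence for processes generating context-free languages.
\emph{J. ACM} 40(3), 1993.

\bibitem{BPS} Y.~Bar-Hillel, M.~Perles, E.~Shamir.
On formal properties of simple phrase structure grammars.
\emph{Z. Phonetik Sprachwiss. Kommunikationsforsch.} 14, 1961.

\bibitem{BCS} O.~Burkart, D.~Caucal, B.~Steffen.
An elementary bisimulation decision procedure for arbitrary context-free processes.
In \emph{MFCS}, 1995.

\bibitem{Caucal} D.~Caucal. Graphes canoniques de graphes algébriques.
\emph{RAIRO Inform. Théor. Appl.} 24, 1990.

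\bibitem{CHS} S.~Christensen, H.~Hüttel, C.~Stirling.
Bisimulation equivalence is decidable for all context-free processes.
\emph{Inf. Comput.} 121(2), 1995.

\bibitem{HJM} Y.~Hirshfeld, M.~Jerrum, F.~Moller.
A polynomial algorithm for deciding bisimilarity of normed context-free processes.
\emph{Theor. Comput. Sci.} 158:143--159, 1996.

\bibitem{Jancar} P.~Jančar.
Bisimilarity on Basic Process Algebra is in 2-ExpTime (an explicit proof).
\emph{Log. Methods Comput. Sci.} 9(1:10), 2013. arXiv:1207.2479.

\bibitem{Jez} A.~Jeż.
Compressed membership for NFA (DFA) with compressed labels is in NP (P).
In \emph{STACS}, pages 136--147, 2012.

\bibitem{JL} N.~D. Jones, W.~T. Laaser.
Complete problems for deterministic polynomial time. \emph{Theor. Comput. Sci.} 3, 1976.

\bibitem{Kiefer} S.~Kiefer. BPA bisimilarity is EXPTIME-hard.
\emph{Inf. Process. Lett.} 113(4), 2013. arXiv:1205.7041.

\bibitem{KH} A.~J. Korenjak, J.~E. Hopcroft. Simple deterministic languages.
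In \emph{7th Symposium on Switching and Automata Theory}, 1966.

\bibitem{Lifshits} Y.~Lifshits. Processing compressed texts: a tractability border.
In \emph{CPM}, 2007. Preliminary version: arXiv:cs/0604058.

\bibitem{LM} M.~Lohrey, C.~Mathissen.
Compressed membership in automata with compressed labels. In \emph{CSR}, 2011.

\bibitem{Plandowski} W.~Plandowski.
Testing equivalence of morphisms on context-free languages. In \emph{ESA}, 1994.

\bibitem{PR} W.~Plandowski, W.~Rytter.
Complexity of language recognition problems for compressed words.
In \emph{Jewels are Forever}, Springer, 1999.

\bibitem{PSV} D.~Poças, G.~Silva, V.~T. Vasconcelos.
Simple grammar bisimilarity, with an application to session type equivalence.
\emph{Log. Methods Comput. Sci.} 22(4:5), 2026. arXiv:2407.04063.

\bibitem{Srba} J.~Srba.
Strong bisimilarity and regularity of Basic Process Algebra is PSPACE-hard.
In \emph{ICALP}, 2002.

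\bibitem{Stallings} J.~R. Stallings. Topology of finite graphs.
\emph{Invent. Math.} 71, 1983.

\bibitem{TV} P.~Thiemann, V.~T. Vasconcelos. Context-free session types.
In \emph{ICFP}, 2016.

\end{thebibliography}

\end{document}
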